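\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dep}{\mathrm{dp}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}

\title{$S$-arithmetic Groups and Generators of Small Height}
\author{Claude}
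\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct fundamental sets for $S$-arithmetic subgroups of reductive groups, with bounds that are polynomial in the height of the group and the discriminant of the number field. We deduce that, once $S$ contains the primes of small norm, the group of $S$-integral points of any linear algebraic group has generators of polynomial height whenever it is finitely generated. The exponent does not depend on the number field or on its degree. This extends Lenstra's theorem on $S$-units and solves a problem of Chinburg and Stover. For a semisimple group we obtain the same bound for the group of integral points.
\end{abstract}

\section{Introduction}

Fix an integer $n\geq1$. Let $K$ be a number field of degree $d$ and absolute discriminant $D_K$, and let $G$ be a closed $K$-subgroup of $\GL_n$, not necessarily connected. We say that $G$ is \emph{defined in degree $e$ and height $H$} if it is the zero set in $\GL_n$ of polynomials of degree at most $e$ in the matrix entries whose coefficients $b_i\in K$ satisfy $\prod_v\max_i(1,|b_i|_v)\leq H$. Let $S$ be a finite set of places that includes the set $S_\infty$ of infinite places. Write $m_S$ for the largest norm of a finite place in $S$, with $m_{S_\infty}=1$, and put $G(O_{K,S})=G(K)\cap \GL_n(O_{K,S})$. We measure $\gamma\in\GL_n(K)$ by
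\[ \|\gamma\|=\prod_v\max(|\gamma|_v,|\gamma^{-1}|_v), \]
where $|\cdot|_v$ is the operator norm. This bounds the height, relative to $K$, of every entry of $\gamma$. Our goal is twofold.

\begin{enumerate}
\item For connected reductive $G$ and suitable $S$, we construct a fundamental set for $G(O_{K,S})$ out of translates of a Siegel set of $\GL_n$ by rational matrices of polynomial height (Proposition \ref{fund_set}).
\item We use this set to bound generators, as follows.
\begin{thm}\label{main}
There is a constant $C$, depending only on $n$ and $e$, with the following property. Let $G\subset\GL_n$ be defined over $K$ in degree $e$ and height $H$, and let $S$ contain every finite place of norm at most $(2D_KH)^C$. If $G(O_{K,S})$ is finitely generated, as it always is when $G$ is reductive, then it is generated by its elements $\gamma$ with
\[ \|\gamma\|\leq (2D_KHm_S)^C. \]
\end{thm}
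\end{enumerate}

Lenstra \cite{Len} proved such a theorem for $\mathbb{G}_m$, and Chinburg and Stover \cite{CS} proved one for the unit group of a division algebra. Their proofs apply Minkowski's theorem in a ring whose nonzero elements are invertible. At the end of \cite[\S1]{CS}, Chinburg and Stover pose the problem of extending these results to general linear algebraic groups. They also ask there whether spectral methods can produce small generators for reductive groups. Grunewald and Segal \cite{GS} had given algorithms for finding generators, but no bounds. Polynomial bounds for orthogonal groups over $\Q$ in at least three variables were proved by Li and Margulis \cite{LM} for $S=S_\infty$, and by Calder\'on \cite{Cal} for all $S$. The exponents in \cite{Len,CS,LM,Cal} are explicit. We do not compute ours, and we make no claim to improve theirs in the cases they treat.

Two other lines of work are close to ours. Mohammadi, Salehi Golsefidy and Thilmany \cite{MST} use the spectral gap to find small representatives in adelic quotients of simply connected groups over $\Q$, following \cite{BuS,LM,EMMV}. Proposition \ref{sc} is a version of their argument that is uniform in $K$. Orr \cite{Orr} and Daw and Orr \cite{DO} prove quantitative forms of the reduction theory of Borel and Harish-Chandra \cite{BHC}. Proposition \ref{siegel} is a variant of Orr's theorem, and Proposition \ref{fund_set} uses self-adjointness in the manner of \cite{BHC}. Tori have no spectral gap. We handle them by comparison with induced tori, an idea that goes back to Ono \cite{Ono}.

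For tori, some hypothesis on $S$ is necessary (Example \ref{pell}). For semisimple groups our construction also applies to the integral points.

\begin{thm}\label{main_2}
There is a constant $C$, depending only on $n$ and $e$, with the following property. If $G\subset \GL_n$ is connected, semisimple and defined over $K$ in degree $e$ and height $H$, then $G(O_K)$ is generated by its elements $\gamma$ with $\|\gamma\|\leq(2D_KH)^C$.
\end{thm}

Section 2 places $G$ in an algebraic family, which is the source of all the uniformity. Section 3 contains the local estimates. In Section 4 we find small representatives for cosets of $G(O_{K,S})$. Section 5 constructs the fundamental set, proves Theorems \ref{main} and \ref{main_2} and gives examples. The geometry of numbers that we need, with constants independent of $d$, is collected in an appendix, which depends only on the notation of \S\ref{heights}.

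\section{Heights and Families of Groups}

\subsection{Heights}\label{heights}

The absolute values $|\cdot|_v$ are normalized so that the product formula holds, and are extended to $\overline{K}_v$. For finite $v$, we write $q_v$ for the norm of $v$, $p$ for its residue characteristic and $\varpi$ for a uniformizer, and we give $\overline K_v^{\,n}$ the maximum norm. For infinite $v$ we use the hermitian length raised to the power $d_v=[K_v:\R]$. Tensor and exterior powers are normed in the same way through their standard bases, and matrices carry the operator norm.

Let $\A$ be the adele ring and $K_\infty=K\otimes\R$. For $g\in\GL_n(\A)$ put
\[ \|g\|_v=\max(|g_v|_v,|g_v^{-1}|_v),\qquad \|g\|=\prod_v\|g\|_v. \]
Then $\|g\|=\|g^{-1}\|\geq1$ and $\|gg'\|\leq\|g\|\|g'\|$. The set $\cK=\prod_v\cK_v$ of elements with $\|g\|=1$ is the standard maximal compact subgroup. If $q_v>\|g\|$, then $g_v\in\GL_n(O_v)$.

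A positive real number, or a positive real diagonal matrix, is regarded as an adelic point by placing it at every infinite place and $1$ at every finite place. We set $\A_S=\prod_{v\in S}K_v\times\prod_{v\notin S}O_v$ and $G(\A_S)=G(\A)\cap\GL_n(\A_S)$.

\begin{defn}
The \emph{depth} of $g\in\GL_n(\A)$ is $\dep(g)=\inf\{\|\delta g\|:\delta\in\GL_n(K)\}$.
\end{defn}

Throughout the paper,
\[ \Delta=2D_KH,\qquad \Theta=\Delta m_S. \]
The letter $C$ denotes a constant that may increase from one occurrence to the next and depends only on $n$ and $e$. Minkowski's bound gives $2^d\leq 2D_K$, so factors of the form $C^d$ are absorbed into $\Delta^C$.

\subsection{Families}\label{families}

After discarding linearly dependent equations and adding zero equations, we may regard the coefficient vector $b$ of $G$ as a $K$-point of an affine space over $\Q$ that depends only on $n$ and $e$. The points of this space whose zero set is a subgroup form a constructible set. By Noetherian induction it is enough to prove the following, for each irreducible closed $\Q$-subvariety $Y$ whose generic point belongs to that set: the theorems hold for all $K$ and all $K$-points $b$ of some dense open subset of $Y$, with a constant depending only on $Y$. The induction uses finitely many $Y$, so \emph{we allow $C$ to depend on $Y$ and on the choices made below}.

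Let $F=\Q(Y)$, and let $G_F\subset \GL_{n,F}$ be the generic group, with its reduced structure. Let $R\subset F$ be the ring generated by the coordinates and by $1/f$, where $f$ is an integral polynomial in the coordinates that is nonzero on $Y$. Any finite collection of $F$-varieties and morphisms extends over $R$ for a suitable $f$, and retains its constructible properties in every fibre. A point $b\in Y(K)$ with $f(b)\neq0$ is a homomorphism $R\to K$. We use the same letter for an object over $R$ and for its specialization at $b$.

In characteristic zero $G_F$ has a Levi decomposition over $F$, even when it is disconnected. Until the last step of \S\ref{proofs}, the letter $G$ denotes the Levi factor. Thus $G$ is reductive but possibly disconnected. We fix the following data over $F$, and choose $f$ so that they extend over $R$.

\begin{enumerate}
\item The group $G$ is a smooth closed subgroup scheme of $\GL_{n,R}$, its identity component $G^0$ is reductive, and $G/G^0$ is finite \'etale. We fix a maximal torus $T$ of $G^0$, and write $Z\subset T$ for the connected centre of $G^0$.
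\item The map $\pi:\tG\to G^0$ is the simply connected cover of the derived group, and $\tT=\pi^{-1}(T)$. We fix a faithful representation of $\tG$ and a basis $X_1,\dots,X_m$ of $\mathrm{Lie}\,\tG$. The integer $m!$ and the determinant of the Killing form are units of $R$, and $\Ad:\tG\to\GL_m$ is a finite morphism.
\item We fix $k$ so that $G^0$ is the pointwise stabilizer in $\GL_n$ of the space $W$ of its invariants in
\[ V=\bigoplus_{0\leq i,j\leq k}(\mathrm{std})^{\otimes i}\otimes(\mathrm{std}^\vee)^{\otimes j}. \]
This is possible by \cite[Proposition 3.1]{Del}. We fix a basis of $W$ that remains a basis of the invariants at every $b$.
\item We fix a finite Galois extension $F'/F$, such that the integral closure $R'$ of $R$ in $F'$ is finite \'etale over $R$, together with the following objects over $R'$:
\begin{itemize}
\item a point in each geometric component of $G$;
\item an isomorphism of $\tG$ with a Chevalley group;
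\item a matrix $c\in\GL_n(R')$ such that $c^{-1}Tc$ is diagonal;
\item a matrix $c_0\in \GL_n(R')$ such that $c_0^{-1}Gc_0$ is defined over a number field contained in $F'$.
\end{itemize}
\end{enumerate}

To see that $c_0$ exists, work over $\overline F$. By the classification of connected reductive groups and their representations, $G^0$ is conjugate to a group defined over $\overline\Q$. The group $G$ is generated by $G^0$ and a finite subgroup of its normalizer \cite[Lemme 5.11]{BoS}. Homomorphisms from a finite group to an algebraic group are rigid in characteristic zero, so this finite subgroup can be conjugated, within the normalizer, into the $\overline\Q$-points.

\begin{defn}
A finite place $v$ is \emph{good} if $b(R)\subset O_v$, and \emph{bad} otherwise. Let $M'_v$ be the maximum of $1$, the numbers $|b_i|_v$ and $|f(b)|_v^{-1}$. Define
\[ M_v=\begin{cases} 1 & v \text{ good},\\ M'_v/|p|_v & v\text{ bad},\\ 2^{d_v}M'_v & v \text{ infinite}.\end{cases} \]
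\end{defn}

Let $L$ be a field factor of $R'\otimes_RK$. It is Galois over $K$, and $\Gal(L/K)$ is a subgroup of the fixed group $\Gal(F'/F)$.

\begin{lemma}\label{sizes}
\begin{enumerate}
\item We have $\prod_vM_v\leq\Delta^C$, and $q_v\leq M_v$ for bad $v$. For every finite $v$ we have $q_v\leq |p|_v^{-1}\leq q_vD_K$.
\item A fixed element of $R'$ has absolute value at most $M_v^C$ under every $K$-embedding $L\to\overline K_v$.
\item The extension $L/K$ is unramified at the good places, and $D_L\leq\Delta^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $f(b)$ and $f(b)^{-1}$ have the same height, so $\prod_vM'_v\leq\Delta^C$. At a bad place $M'_v\geq q_v$. If $e_v$ is the absolute ramification index, then $|p|_v^{-1}=q_v^{e_v}$, and $\prod_vq_v^{e_v-1}$ divides $D_K$. This proves (1). Part (2) holds for elements of $R$, which are integral polynomials in the generators, and hence for elements integral over $R$. For (3), recall that $R'$ is \'etale over $R$. If $l=[L:K]$, the usual bound for the different shows that the relative discriminant has norm at most $\bigl((l!)^d\prod_{v\text{ bad}}q_v\bigr)^l$.
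\end{proof}

Fix a norm on $X_*(T)\otimes\R$. For each subgroup $\Sigma$ of $\Gal(F'/F)$, fix bases of $X_*(T)^\Sigma$ and $X_*(Z)^\Sigma$. Given an embedding $L\to\overline K_v$, define $\ell:T(\overline K_v)\to X_*(T)\otimes\R$ by $\langle\chi,\ell(t)\rangle=\log|\chi(t)|_v$. This homomorphism is equivariant for the decomposition group. The weights of $T$ on the standard representation generate $X^*(T)$, and $c$ diagonalizes $T$. Therefore
\begin{equation}\label{torus_norm}
C^{-1}|\ell(t)|\leq\log\|t\|_v\leq C\bigl(|\ell(t)|+\log M_v\bigr).
\end{equation}

\section{Local Estimates}

\subsection{Infinite Places}

Call a real or complex algebraic subgroup of $\GL_n$ \emph{self-adjoint} if it is stable under the conjugate transpose $g\mapsto g^*$. Every reductive subgroup is conjugate to a self-adjoint one. The unitary elements of a self-adjoint group form a maximal compact subgroup, which meets every connected component (\cite{Mos}, \cite[\S3.2]{PR}).

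\begin{lemma}\label{mostow}
For each infinite place $v$ there is $h_v\in\GL_n(K_v)$ such that $\|h_v\|_v\leq M_v^C$ and $h_v^{-1}Gh_v$ is self-adjoint.
\end{lemma}

\begin{proof}
Extend $K\to K_v$ to an embedding $L\to\C$. There are only finitely many possibilities for the complex group $c_0^{-1}Gc_0$. Multiplying $c_0$ by one of finitely many fixed matrices, we obtain $h\in\GL_n(\C)$ with both required properties. This settles the case of a complex place.

Let $v$ be real. For a positive definite hermitian matrix $P$, put $\theta_P(g)=P(g^*)^{-1}P^{-1}$. The group $h^{-1}Gh$ is self-adjoint exactly when $\theta_{hh^*}$ preserves $G(\C)$. Take $P=hh^*$. Since $G$ is real, $\theta_{\overline P}$ also preserves $G(\C)$, so $x=\overline PP^{-1}$ normalizes $G$. The matrix $x$ is diagonalizable with positive eigenvalues. Hence $x^{1/2}$ lies in the Zariski closure of the group generated by $x$, and normalizes $G$ too. It follows that $\theta_{P_1}$ preserves $G(\C)$, where $P_1=x^{1/2}P$.

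The matrix $P_1$ is the geometric mean of $P$ and $\overline P$. The geometric mean is symmetric, so $P_1$ is real. It is also monotone, so the eigenvalues of $P_1$ lie between the extreme eigenvalues of $P$. We take $h_v=P_1^{1/2}$.
\end{proof}

From now on $h\in\GL_n(\A)$ is the element with these components at the infinite places and $1$ at the finite places. Thus $\|h\|\leq\Delta^C$.

\subsection{Finite Places}\label{finite}

Let $v$ be finite and put $N_v=M_v/|p|_v$. Choose $t_v\in K_v$ with $|t_v|_v=N_v^{-C}$, where $C$ is a large integer. By Lemma \ref{sizes} and the Campbell--Hausdorff formula,
\[ J_v=\exp\Bigl(t_v\sum_iO_vX_i\Bigr) \]
is an open pro-$p$ subgroup of $\tG(K_v)$, and $\pi(J_v)\subset\GL_n(O_v)$. Its volume is $|t_v|_v^m$ for the Haar measure attached to the basis $X_1,\dots,X_m$.

\begin{prop}\label{local_gen}
The group $G(K_v)$ is generated by its elements $x$ with $\|x\|_v\leq N_v^C$.
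\end{prop}

\begin{proof}
The group $G(K_v)$ acts on the building of $\tG$ over $K_v$. We use the following facts from \cite{Tit}. The pro-$p$ group $J_v$ fixes some chamber pointwise. The group $\tG(K_v)$ is transitive on chambers, and is generated by the stabilizers of the faces of any one of them. The stabilizer of a face in $\mathrm{Aut}(\tG)(K_v)$ is compact. It follows that $G(K_v)$ is generated by the stabilizers of the faces of a chamber fixed by $J_v$, the chamber itself included. Let $P$ be one of these stabilizers and let $x\in P$. Then $P\supset\pi(J_v)$, and $\Ad(P)$ preserves a lattice $\Lambda$ in $\mathrm{Lie}\,\tG\otimes K_v$.

We first bound $\Ad(x)$. Let $u=\exp(t_v\,\ad X_i)\in\Ad(P)$. The eigenvalues of $u-1$ have absolute value at most $|p|_v$, so $(u-1)^m\in p\,\mathrm{End}(\Lambda)$ by the Cayley--Hamilton theorem. The number $(m!)^mp^{\lfloor j/m\rfloor}/j$ is $p$-integral for every $j\geq1$. The series for $\log u$ therefore gives
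\[ (m!)^mt_v\,\ad X_i\in\mathrm{End}(\Lambda). \]
Conjugation by $\Ad(x)$ preserves $\mathrm{End}(\Lambda)$. Hence the Killing form of $\Ad(x)X_i$ and $X_j$ has absolute value at most $|(m!)^mt_v|_v^{-2}$. Since the Killing form is invertible over $R$, the matrix of $\Ad(x)$ has norm at most $N_v^C$. The same holds for $x^{-1}$.

Over $\overline K_v$ write $x=x_0\pi(s)z$, where $x_0$ is the chosen point of the component of $x$, $s\in\tG(\overline K_v)$ and $z\in Z(\overline K_v)$. Then $\Ad(s)^{\pm1}$ has norm at most $N_v^C$. As $\Ad$ is finite over $R$, the entries of $\pi(s)^{\pm1}$ satisfy monic equations with coefficients bounded by $N_v^C$. Thus $y=x_0\pi(s)$ has $\|y\|_v\leq N_v^C$.

For $\sigma\in\Gal(\overline K_v/K_v)$, the equality $\sigma(x)=x$ gives $\sigma(z)z^{-1}=\sigma(y)^{-1}y$. By \eqref{torus_norm}, $|\sigma\ell(z)-\ell(z)|\leq C\log N_v$. Averaging over the decomposition group $\Sigma$, we see that $\ell(z)$ is within $C\log N_v$ of $X_*(Z)^\Sigma\otimes\R$. So there is $\lambda\in X_*(Z)^\Sigma$ with $|\ell(z\lambda(\varpi)^{-1})|\leq C\log N_v$. By \eqref{torus_norm} again, $\|x\lambda(\varpi)^{-1}\|_v\leq N_v^C$. Finally, $\lambda(\varpi)$ is a product of elements $\lambda_j(\varpi)^{\pm1}$, with $\lambda_j$ in the fixed basis of $X_*(Z)^\Sigma$, and each of these has norm at most $N_v^C$.
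\end{proof}

\begin{defn}\label{omega}
Let $\Omega$ be the set of $\omega\in G(\A_S)$ such that $h^{-1}\omega h$ is unitary at the infinite places and $\|h^{-1}\omega h\|\leq\Theta^C$.
\end{defn}

The set $\Omega$ is symmetric and contains $1$. By Lemmas \ref{sizes} and \ref{mostow} and Proposition \ref{local_gen}, we may fix the constant so that \emph{$G(\A_S)$ is generated by $\Omega$ and the identity component of the Lie group $G(K_\infty)$}.

\section{Small Representatives}

In this section $G$ is connected and reductive. We show that an element of $G(\A_S)$ that can be made small by $\GL_n(K)$ can also be made small by $G(O_{K,S})$.

\subsection{Simply Connected Groups}

We use property $(\tau)$ in the following uniform form.

\begin{thm}\label{tau}
Let $\mathbf H$ be an absolutely almost simple, simply connected group over a number field $E$. Let $w$ be a place of $E$, and let $\mathcal H\subset\mathbf H(E_w)$ be a compact subgroup. Assume one of the following:
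\begin{itemize}
\item $w$ is finite, $\mathbf H$ is split at $w$, and $\mathcal H$ is the group of integral points of a Chevalley model;
\item $w$ is infinite, $\mathbf H(E_w)$ is not compact, and $\mathcal H$ is maximal compact.
\end{itemize}
There are $c_1,\eta>0$, depending only on $\dim\mathbf H$, such that
\[ |\langle a\phi,\psi\rangle|\leq c_1|\Ad(a)|_w^{-\eta}\,\|\phi\|_2\|\psi\|_2 \]
for all $a\in\mathbf H(E_w)$ and all $\mathcal H$-invariant $\phi,\psi\in L^2(\mathbf H(E)\backslash\mathbf H(\A_E))$ of mean zero. The norm of $\Ad(a)$ is taken with respect to the Chevalley lattice or the Cartan inner product.
\end{thm}

At a finite split place, this is Oh's bound \cite[Theorem 1.1]{Oh} when the rank is at least two. In rank one it follows from the Jacquet--Langlands correspondence and the bound of Gelbart and Jacquet \cite{GJ}. At an infinite place it is the theorem completed by Clozel \cite{Clo}; for its independence of $E$ and $\mathbf H$, see \cite[\S6]{EMV}, \cite[\S4]{EMMV} and \cite[Theorem A]{Lev}. Only the finite case is needed for Theorem \ref{main}.

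By \cite[Theorem 1.1]{LMO}, some finite place $\mathfrak p$ of $K$ splits completely in $L$ and has $q_{\mathfrak p}\leq 2D_L^{A}$, where $A$ is an absolute constant. Fix such a place. Then $q_{\mathfrak p}\leq\Delta^C$. It may be good or bad.

\begin{prop}\label{sc}
Let $s\in\tG(\A)$.
\begin{enumerate}
\item There is $\gamma\in\tG(K)$ such that $\|\pi(\gamma^{-1}s)\|\leq(\Delta\,\dep(\pi(s)))^C$ and $\pi(\gamma^{-1}s)_v\in\GL_n(O_v)$ for every finite $v\neq\mathfrak p$.
\item If $s\in\tG(K_\infty)$, the same holds with $\pi(\gamma^{-1}s)_v\in\GL_n(O_v)$ for every finite $v$.
\end{enumerate}
\end{prop}

\begin{proof}
For infinite $v$, let $\mathcal H_v=\pi^{-1}(h_v\cK_vh_v^{-1})$, a maximal compact subgroup of $\tG(K_v)$. Let $\mathcal H_{\mathfrak p}$ be the group of $O_{\mathfrak p}$-points of the Chevalley model given by $R'\to L\to K_{\mathfrak p}$. Define a compact set $\cU=\prod_v\cU_v$ by
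\[ \cU_v=\begin{cases}\tG(O_v)& v\text{ good},\\ J_v& v\text{ bad},\\ \exp\{\sum_i x_iX_i:|x_i|_v\leq M_v^{-C}\}\cdot\mathcal H_v& v\text{ infinite}.\end{cases} \]
In case (1), replace $\cU_{\mathfrak p}$ by $\cU_{\mathfrak p}\mathcal H_{\mathfrak p}$. Then $\|\pi(u)\|_v\leq M_v^C$ for all $u\in\cU$ and all $v$.

Let $\mu$ be the Tamagawa measure, which is $D_K^{-m/2}$ times the product of the local measures attached to $X_1,\dots,X_m$. The quotient $\tG(K)\backslash\tG(\A)$ has volume $1$, by \cite{Kot} and the Hasse principle \cite[Theorem 6.6]{PR}. At a good place, the order formula for finite semisimple groups shows that $\cU_v$ has volume at least $(1-q_v^{-2})^n$. At the other places the volume is at least $M_v^{-C}$. Since $\zeta_K(2)\leq\zeta(2)^d$, we obtain $\mu(\cU)\geq\Delta^{-C}$.

Consider the function
\[ \Phi_s(x)=\#\{\gamma\in\tG(K):\gamma x\in s\cU\} \]
on $\tG(K)\backslash\tG(\A)$. Its values are at most the number of $\gamma\in\tG(K)\cap s\cU\cU^{-1}s^{-1}$. Choose $\delta\in\GL_n(K)$ so that $y=\delta\pi(s)$ has $\|y\|\leq2\,\dep(\pi(s))$. For each such $\gamma$, the entries of $\delta\pi(\gamma)\delta^{-1}\in\GL_n(K)$ are bounded at $v$ by $\|y\|_v^2M_v^C$. The kernel of $\pi$ has bounded order. By Lemma \ref{numbers}(1), there is therefore a number $B=(\Delta\,\dep(\pi(s)))^C$ with
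\[ 0\leq\Phi_s\leq B,\qquad 0\leq\Phi_1\leq B,\qquad \mu(\cU)\geq B^{-1}. \]

Write $\tG=G_1\times G_2$ as follows. In case (1), take $G_2=1$. In case (2), let $G_2$ be the product of the $K$-simple factors whose groups of $K_\infty$-points are compact. Then $G_2(K_\infty)\subset\prod_{v\mid\infty}\mathcal H_v$, so in both cases we may assume that $s\in G_1(\A)$. By unfolding and the left invariance of Haar measure, $\Phi_s$ and $\Phi_1$ have the same average $\Psi$ over $G_1(K)\backslash G_1(\A)$. The integral of $\Psi$ is $\mu(\cU)$, so $\|\Psi\|_2^2\geq B^{-2}$.

Write $G_1=\prod_i\mathrm{Res}_{E_i/K}\mathbf H_i$ with each $\mathbf H_i$ absolutely almost simple. There are at most $n$ factors. Choose a place $w_i$ of $E_i$: above $\mathfrak p$ in case (1), and infinite with $\mathbf H_i(E_{i,w_i})$ noncompact in case (2). Choose $a_i\in\mathbf H_i(E_{i,w_i})$ with
\[ c_1|\Ad(a_i)|^{-\eta}\leq\tfrac12B^{-4},\qquad \|\pi(a_i)\|\leq B^C. \]
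In case (1), a suitable power of $\lambda(\varpi)$ will do, where $\lambda$ is a coroot of the Chevalley model. In case (2), take $a_i$ on a one-parameter subgroup for which $h^{-1}\pi(a_i)h$ is positive hermitian. The upper bound then holds because the weights of $\pi$ are fixed rational combinations of the roots. Put $a=\prod_ia_i$.

The space $L^2(\tG(K)\backslash\tG(\A))$ is the tensor product of the corresponding spaces for the $\mathbf H_i$ and for $G_2$. On the $i$-th factor, consider translation by $a_i$, preceded and followed by averaging over the chosen compact subgroup at $w_i$. This operator fixes the constants. By Theorem \ref{tau}, it has norm at most $\frac12B^{-4}$ on their orthogonal complement. The functions $\Phi_1$ and $\Phi_s$ are invariant under these compact subgroups, so
\[ \langle a\Phi_1,\Phi_s\rangle\geq\|\Psi\|_2^2-\tfrac12B^{-4}\|\Phi_1\|_2\|\Phi_s\|_2>0. \]
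Hence $\Phi_1(xa)\Phi_s(x)\neq0$ for some $x$. This gives $\gamma\in\tG(K)$ with $\gamma^{-1}s\in\cU a^{-1}\cU^{-1}$, and both assertions follow.
\end{proof}

\subsection{Tori}

For a $K$-torus $T'$, let $A_{T'}\subset T'(K_\infty)$ be the group generated by the images of $\R_{>0}$ under the $K$-rational cocharacters of $T'$. Since $\tT\times Z\to T$ is an isogeny, $A_T=\pi(A_{\tT})A_Z$. The induced torus in the next proof is the one used in \cite{CTS} to construct flasque resolutions.

\begin{prop}\label{torus}
Every $t\in T(\A)$ can be written as $t=\tau a y$ with $\tau\in T(K)$, $a\in A_T$ and $\|y\|\leq\Delta^C$.
\end{prop}

\begin{proof}
For each subgroup $\Sigma\subset\Gal(L/K)$ and each $\lambda$ in the fixed basis of $X_*(T)^\Sigma$, compose $\lambda$ with the norm to obtain
\[ \nu_{\Sigma,\lambda}:\mathrm{Res}_{L^\Sigma/K}\mathbb G_m\to T. \]
Let $\nu:I\to T$ be the product of these maps. The number of factors of $I$ is bounded.

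Let $w\mid v$ be a place of $L$ with decomposition group $\Sigma$. Then $\ell(t_v)\in X_*(T)^\Sigma\otimes\R$. The completion of $L^\Sigma$ below $w$ is $K_v$, and on this copy of $K_v^\times$ the map $\nu_{\Sigma,\lambda}$ is $\lambda$ itself. So $\ell(\nu(I(K_v)))$ contains $X_*(T)^\Sigma\otimes\R$ when $v$ is infinite, and contains $(\log q_v)X_*(T)^\Sigma$ when $v$ is finite. If $v$ is good, then $L_w/K_v$ is unramified, and $\ell(t_v)$ lies in the latter lattice. We can therefore choose $r\in I(\A)$ so that $\ell(t_v\nu(r_v)^{-1})$ vanishes at the good and the infinite places, and has norm at most $C\log q_v$ at the bad places. By \eqref{torus_norm} and Lemma \ref{sizes}, $\|t\nu(r)^{-1}\|\leq\Delta^C$.

Now apply Lemma \ref{numbers}(2) over each field $L^\Sigma$. It writes each component of $r$ as $\alpha\rho y'$, with $\alpha\in(L^{\Sigma})^\times$, $\rho\in\R_{>0}$ and $\|y'\|\leq D_L$. The map $\nu_{\Sigma,\lambda}$ sends $\alpha$ into $T(K)$ and $\rho$ into $A_T$. By \eqref{torus_norm}, the image of $y'$ has norm at most $\bigl(M_v\prod_{u\mid v}\|y'\|_u\bigr)^C$ at $v$. The product of these bounds is at most $\Delta^C$.
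\end{proof}

\subsection{Reductive Groups}

\begin{lemma}\label{index}
The set $N=G(K)\,\pi(\tG(\A))\,T(\A)$ is a normal subgroup of $G(\A)$ of index at most $C$.
\end{lemma}

\begin{proof}
Let $G'=\tG\rtimes T$, where $T$ acts by conjugation. The map $(s,t)\mapsto\pi(s)t$ gives a central extension $1\to\tT\to G'\to G\to1$. Since $\tT$ is connected, Lang's theorem shows that the connecting maps define a homomorphism
\[ \partial:G(\A)\to\bigoplus_vH^1(K_v,\tT) \]
with kernel $\pi(\tG(\A))T(\A)$. Thus $N=\partial^{-1}(\partial G(K))$ is a normal subgroup.

By Tate--Nakayama duality \cite[\S6.3]{PR}, the cokernel of $H^1(K,\tT)\to\bigoplus_vH^1(K_v,\tT)$ has order at most $\#H^1(L/K,X^*(\tT))$. Likewise, the group of locally trivial classes in $H^1(K,T)$ has order at most $\#H^2(L/K,X^*(T))$. Both numbers are bounded.

Consider the group of pairs $(g,\xi)\in G(\A)\times H^1(K,\tT)$ such that $\xi$ localizes to $\partial g$. Its projection to $G(\A)$ has bounded index. For such a pair, the image $\xi'$ of $\xi$ in $H^1(K,G')$ is locally trivial, and so is its further image in $H^1(K,T)$. The pairs for which this last image is trivial thus form a subgroup of bounded index. It suffices to show that $g\in N$ for these pairs.

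For such a pair, $\xi'$ comes from a class in $H^1(K,\tG)$. The projection $G'\to T$ is split, so each map $H^1(K_v,\tG)\to H^1(K_v,G')$ has trivial kernel. The class in $H^1(K,\tG)$ is therefore locally trivial, and hence trivial by the Hasse principle \cite[Theorem 6.6]{PR}. So $\xi'$ is trivial, $\xi$ comes from $G(K)$, and $g\in N$.
\end{proof}

\begin{defn}
The pair $(G,S)$ is \emph{admissible} if one of the following holds:
\begin{enumerate}
\item[(i)] $S$ contains every finite place of norm at most $\Delta^C$, where $C$ is fixed so that $\Delta^C$ exceeds $q_{\mathfrak p}$, the norms of the bad places and the bound in Proposition \ref{torus};
\item[(ii)] $G$ is semisimple and $S=S_\infty$.
\end{enumerate}
\end{defn}

\begin{thm}\label{descent}
Let $(G,S)$ be admissible. For every $g\in G(\A_S)$ there is $\gamma\in G(O_{K,S})$ with $\|\gamma^{-1}g\|\leq(\Theta\,\dep(g))^C$.
\end{thm}

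\begin{proof}
In case (ii), the identity component of $G(K_\infty)$ is $\pi(\tG(K_\infty))$. By Lemma \ref{mostow}, $g=\pi(s)y$ with $s\in\tG(K_\infty)$ and $y\in h\cK h^{-1}$. The result follows from Proposition \ref{sc}(2).

Consider case (i). The identity component of $G(K_\infty)$ has no proper subgroup of finite index, so it lies in $N$. Hence the image of $G(\A_S)$ in $G(\A)/N$ is generated by $\Omega$. By Lemma \ref{index}, $g$ is an element of $N$ times a product of boundedly many elements of $\Omega$. The subgroup $\pi(\tG(\A))$ is normal in $G(\A)$, so Proposition \ref{torus} gives
\[ g=\gamma_1\,\pi(s)\,z\,y, \]
where $\gamma_1\in G(K)$, $s\in\tG(\A)$, $z\in A_Z$, $y\in G(\A_S)$ and $\|y\|\leq\Theta^C$. Here we used that the small factor supplied by Proposition \ref{torus} lies in $\GL_n(O_v)$ for $v\notin S$.

Next we bound $z$. Decompose $K^n=\bigoplus_iV_i$ into weight spaces for the maximal $K$-split subtorus of $Z$. The space $V_i$ is stable under $G$, and $z$ acts on it by a real scalar $z_i>0$. Put $n_i=\dim V_i$. Let $\chi_i$ be the determinant of $G$ on $V_i$, and let $\xi_i\in\bigwedge^{n_i}K^n$ span $\bigwedge^{n_i}V_i$. The space $V_i\otimes L$ is spanned by columns of $c$, so $\prod_v|\xi_i|_v\leq\Delta^C$. Choose $\delta\in\GL_n(K)$ so that $x=\delta g$ has $\|x\|\leq2\,\dep(g)$. We have
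\[ \chi_i(g)^{-1}\xi_i=x^{-1}\delta\xi_i,\qquad\prod_v|\delta\xi_i|_v\geq1. \]
So the idele norm $|\chi_i(g)|$ is at most $\Delta^C\|x\|^n$. On the other hand, $\prod_i|\chi_i(g)|=|\det x|\geq\|x\|^{-n}$. Hence $|\chi_i(g)|^{\pm1}\leq(\Delta\,\dep(g))^C$ for every $i$. Since $|\chi_i(g)|=z_i^{dn_i}|\chi_i(y)|$, and $c$ diagonalizes $z$, we conclude that $\|z\|\leq(\Theta\,\dep(g))^C$.

It follows that $\dep(\pi(s))\leq(\Theta\,\dep(g))^C$. By Proposition \ref{sc}(1), $\pi(s)=\gamma_2y'$ with $\gamma_2\in G(K)$, $y'\in G(\A_S)$ and $\|y'\|\leq(\Theta\,\dep(g))^C$. Put $\gamma=\gamma_1\gamma_2$. Then $\gamma^{-1}g=y'zy$ satisfies the required bound. Both $g$ and $y'zy$ lie in $G(\A_S)$, so $\gamma\in G(O_{K,S})$.
\end{proof}

\section{Generators of Small Height}

\subsection{A Fundamental Set}

Let $\fS\subset\GL_n(\A)$ be the open Siegel set of Proposition \ref{reduction}. Its elements have the form $ya\kappa$, where $y$ is upper triangular with $\|y\|\leq\Delta^C$, $a=\mathrm{diag}(a_1,\dots,a_n)$ with $a_1\geq\dots\geq a_n>0$, and $\kappa\in\cK$. Unlike Theorem \ref{descent}, the next result gives a bound that does not depend on the depth of $g$.

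\begin{prop}\label{fund_set}
Let $G$ be connected and reductive, and let $(G,S)$ be admissible. For every $g\in G(\A_S)$ there are $\gamma\in G(O_{K,S})$ and $\delta'\in\GL_n(K)$ such that
\[ \gamma^{-1}gh\in\delta'\fS,\qquad\|\delta'\|\leq\Theta^C. \]
\end{prop}

\begin{proof}
Write $gh=\delta ya\kappa$ with $\delta\in\GL_n(K)$ and $ya\kappa\in\fS$. Recall the tensor space $V$ and the subspace $W=V^G$. Each standard basis vector of $V$ has a weight $\chi$ for the diagonal torus, and $a$ acts on it by $\chi(a)>0$. Let $V^{\geq t}$ be the span of the basis vectors with $\chi(a)\geq t$, and define $V^{>t}$ similarly. Since $a_1\geq\dots\geq a_n$, these subspaces are stable under upper triangular matrices.

Let $w$ belong to the fixed basis of $W$. As $gw=w$, we have
\begin{equation}\label{tensor}
\delta^{-1}w=ya\kappa h^{-1}w .
\end{equation}
Consider a coordinate of this $K$-rational vector at a basis vector with $\chi(a)=t$. It does not depend on the component of $a\kappa h^{-1}w$ in $V^{>t}$. So the product of its absolute values over all places is at most $(Qt)^d$, where $Q\geq1$ satisfies $Q^d=\Delta^C$. By the product formula, this coordinate vanishes if $t<1/Q$. Hence $\delta^{-1}W\subset V^{\geq1/Q}$. By \eqref{tensor}, for each infinite $v$ the space
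\[ W'_v=\kappa_vh_v^{-1}(W\otimes K_v) \]
is contained in $V^{\geq1/Q}\otimes K_v$.

Let $\iota$ be the conjugate-linear involution of $V\otimes K_v$ obtained by exchanging each standard basis vector of $K_v^n$ with its dual. It satisfies $\iota(xu)=(x^*)^{-1}\iota(u)$ for $x\in\GL_n(K_v)$, and it inverts weights. The space $W'_v$ is the space of invariants of the self-adjoint group $\kappa_vh_v^{-1}Gh_v\kappa_v^{-1}$, so it is stable under $\iota$. Therefore $W'_v$ involves only weights in the set
\[ \mathcal M=\{\chi:Q^{-1}\leq\chi(a)\leq Q\}. \]

Define a positive diagonal matrix $a'$ by letting $\log a'$ be the orthogonal projection of $\log a\in\R^n$ onto the span of $\mathcal M$. Then $\chi(a')=\chi(a)$ for all $\chi\in\mathcal M$. There are boundedly many possibilities for $\mathcal M$, so the entries of $a'$ lie between $Q^{-C}$ and $Q^C$. Thus $\|a'\|\leq\Delta^C$. Put
\[ g'=\delta ya'\kappa h^{-1}. \]
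At the finite places $g'$ agrees with $g$. At an infinite place $v$, the matrices $a$ and $a'$ agree on $W'_v$, so \eqref{tensor} shows that $g'_v$ fixes $W$ pointwise. Hence $g'\in G(\A_S)$, and $\dep(g')\leq\|\delta^{-1}g'\|\leq\Delta^C$.

By Theorem \ref{descent}, there is $\gamma\in G(O_{K,S})$ with $\|\gamma^{-1}g'\|\leq\Theta^C$. Then $\delta'=\gamma^{-1}\delta=(\gamma^{-1}g')(\delta^{-1}g')^{-1}$ has the required properties.
\end{proof}

\subsection{Proofs of the Main Theorems}\label{proofs}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main_2}]
Write $\Gamma=G(O_{K,S})$. We proceed in three steps.

\medskip\noindent
\emph{Connected reductive groups.} Let $(G,S)$ be admissible. We use the classical argument that obtains generators from an open fundamental set; compare \cite{Mac} and \cite[\S4]{CS}. Let $\cF$ be the set of $g\in G(\A_S)$ such that $gh\in\delta\fS$ for some $\delta\in\GL_n(K)$ satisfying the bound of Proposition \ref{fund_set}. Then $\cF$ is open in $G(\A_S)$, and $\Gamma\cF=G(\A_S)$. Put
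\[ \mathcal E=\{\gamma\in\Gamma:\gamma\cF\cap\cF\Omega\neq\emptyset\}. \]
If $\gamma\in\mathcal E$, then $\gamma\delta_2x_2=\delta_1x_1(h^{-1}\omega h)$ with $\|\delta_i\|\leq\Theta^C$, $x_i\in\fS$ and $\omega\in\Omega$. Proposition \ref{siegel}, applied to $\delta_1^{-1}\gamma\delta_2$, gives $\|\gamma\|\leq\Theta^C$.

Let $\Gamma'$ be the subgroup generated by $\mathcal E$. The open sets $\Gamma'\cF$ and $(\Gamma\setminus\Gamma')\cF$ cover $G(\A_S)$, and they are disjoint because $1\in\Omega$. So $\Gamma'\cF$ is open and closed. It is therefore stable under right multiplication by the identity component of $G(K_\infty)$. It is also stable under right multiplication by $\Omega$, since $\cF\Omega\subset\mathcal E\cF$. These two sets generate $G(\A_S)$, so $\Gamma'\cF=G(\A_S)$. Hence $\Gamma'=\Gamma$. This proves Theorem \ref{main_2}, and also Theorem \ref{main} for connected reductive groups.

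\medskip\noindent
\emph{Disconnected reductive groups.} From now on $S$ satisfies condition (i) for $G^0$. It is enough to show that, for each $\gamma\in\Gamma$, the coset $G^0(O_{K,S})\gamma$ contains an element of norm at most $\Theta^C$. We claim that for every place $v$ there is $y_v\in G^0(K_v)\gamma$ with $\|y_v\|_v\leq M_v^C$.
\begin{itemize}
\item If $v$ is infinite, this follows from Lemma \ref{mostow}.
\item If $v$ is bad, then $N_v\leq M_v^2$. By Proposition \ref{local_gen}, the group $G(K_v)/G^0(K_v)$ is generated by images of elements of norm at most $M_v^C$. Its order is bounded, so the claim follows.
\item If $v$ is good, the image of $\gamma$ in the finite \'etale scheme $G/G^0$ extends to an $O_v$-point. The fibre over this point is a $G^0$-torsor over $O_v$. It has an $O_v$-point by Lang's theorem and Hensel's lemma.
\end{itemize}
Then $y=(y_v)$ lies in $G(\A_S)$, and $\|y\|\leq\Delta^C$. The element $\gamma y^{-1}\in G^0(\A_S)$ has depth at most $\Delta^C$. By Theorem \ref{descent}, there is $\gamma_0\in G^0(O_{K,S})$ with $\|\gamma_0^{-1}\gamma y^{-1}\|\leq\Theta^C$. Thus $\|\gamma_0^{-1}\gamma\|\leq\Theta^C$.

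\medskip\noindent
\emph{Arbitrary groups.} Now let $G=U\rtimes G^{\mathrm{red}}$ be the Levi decomposition fixed in \S\ref{families}. Let $\mathfrak u=\mathfrak u^1\supset\mathfrak u^2\supset\cdots$ be the lower central series of $\mathrm{Lie}\,U$. We may assume that $R$ was chosen with the following further properties:
\begin{itemize}
\item the Levi decomposition holds over $R$, and $n!\in R^\times$;
\item $\exp:\mathfrak u\to U$ is an isomorphism of $R$-schemes;
\item the modules $\mathfrak u^j/\mathfrak u^{j+1}$ are free, and $[\mathfrak u,\mathfrak u^j]=\mathfrak u^{j+1}$ over $R$.
\end{itemize}
Let $Y_1,\dots,Y_r\in\mathfrak u$ lift a basis of $\mathfrak u/\mathfrak u^2$.

The set $S$ contains the bad places, so $b(R)\subset O_{K,S}$. Hence $\Gamma=U(O_{K,S})\rtimes\Gamma^{\mathrm{red}}$, where $\Gamma^{\mathrm{red}}=G^{\mathrm{red}}(O_{K,S})$. Consider the quotient $P=\bigoplus_iO_{K,S}Y_i$ of $U(O_{K,S})$. Commutators induce the Lie bracket on the graded pieces, and brackets generate each later piece additively. By induction along the central series, a subgroup of $U(O_{K,S})$ that maps onto $P$ is the whole group.

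Suppose that $\Gamma$ is finitely generated. Then so is its quotient $P\rtimes\Gamma^{\mathrm{red}}$, and therefore $P$ is a finitely generated $\Z[\Gamma^{\mathrm{red}}]$-module. Let $\Lambda=\bigoplus_iO_KY_i$. There is an $S$-unit $\beta$ such that $\beta^{-1}\Lambda$ contains a set of generators of this module. Multiplication by $\beta$ is an automorphism of the module $P$, so $\Lambda$ also generates it.

It follows that $\Gamma$ is generated by $\Gamma^{\mathrm{red}}$ and the elements $\exp(\alpha Y_i)$, where $\alpha$ runs through any set of additive generators of $O_K$. We take the generators given by Lemma \ref{numbers}(3). Since $\|\exp(\alpha Y_i)\|_v\leq M_v^C\max(1,|\alpha|_v)^n$, these elements have norm at most $\Delta^C$. The group $\Gamma^{\mathrm{red}}$ was treated in the second step, so the proof is complete.
\end{proof}

\subsection{Examples}

\begin{examp}
Let $\mathfrak O$ be an associative unital $O_K$-algebra that is free of rank $n$, with structure constants of height at most $H$. In the left regular representation, its unit group is the centralizer of the right multiplications. It is therefore defined in degree $1$ and height $2^dH$. Theorem \ref{main} applies to $(\mathfrak O\otimes O_{K,S})^\times$, with $C$ depending only on $n$. The group is finitely generated whenever $\mathfrak O\otimes K$ is semisimple. In the same way, the theorem applies to the automorphism group of any tensor, such as a form of any degree or a Lie algebra. These groups are often neither connected nor reductive.
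\end{examp}

\begin{examp}\label{pell}
Let $K=\Q$ and $D=2\cdot25^j$ with $j\geq1$. Consider the norm torus
\[ G=\left\{\begin{pmatrix}x&Dy\\ y&x\end{pmatrix}:x^2-Dy^2=1\right\}, \]
which is defined in degree $2$ and height $D$. Write $(3+2\sqrt2)^r=x_r+y_r\sqrt2$. Since $y_1=2$, $y_2=12$ and $y_3=70$, the least $r>0$ with $5^j\mid y_r$ is $3\cdot5^{j-1}$. So every generating set of $G(\Z)$ contains an element with $\log\|\gamma\|\gg\sqrt D$. Thus the hypothesis on $S$ cannot be removed from Theorem \ref{main}, and Theorem \ref{main_2} does not extend to reductive groups.
\end{examp}

\begin{examp}
The group $\mathbb G_a(O_{K,S})$ is not finitely generated when $S\neq S_\infty$, so finite generation must be assumed in Theorem \ref{main}. For $G=\{\mathrm{diag}(t,t^e)\}$ over $\Q$, every generating set of the group of $S$-integral points contains an element of norm at least $m_S^e$. So $C$ must depend on $e$.
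\end{examp}

\section{Appendix: Geometry of Numbers and Siegel Sets}

The results in this appendix are classical for a fixed field. We include proofs because we need bounds that are polynomial in $D_K$ uniformly in $d$. Here $C$ depends only on $n$.

\subsection{Adeles and Ideles}

\begin{lemma}\label{numbers}
\begin{enumerate}
\item Let $r_v\geq1$, with $r_v=1$ for almost all $v$, and put $r=\prod_vr_v$. At most $3^dr$ elements $\alpha\in K$ satisfy $|\alpha|_v\leq r_v$ for all $v$.
\item Every idele can be written as $\alpha\rho y$ with $\alpha\in K^\times$, $\rho\in\R_{>0}$, $|y|=1$ and $\|y\|\leq D_K$.
\item Call an adele $y$ \emph{short} if it is integral at the finite places and $\prod_{v\mid\infty}\max(1,|y|_v)\leq2^dD_K$. Every adele is congruent modulo $K$ to a short one, and $O_K$ is generated additively by its short elements.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The conditions at the finite places define a fractional ideal $\mathfrak a$. Let $l=\lfloor2r^{1/d}\rfloor+1$. If two solutions $\alpha,\alpha'$ are congruent modulo $l\mathfrak a$, then $\prod_v|(\alpha-\alpha')/l|_v\leq(2/l)^dr<1$, so $\alpha=\alpha'$. Hence there are at most $l^d\leq3^dr$ solutions.

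(2) Dividing by $\rho$, we may assume that the given idele $x$ has $|x|=1$. Let $\tau=D_K^{1/2d}\in\R_{>0}$. By Minkowski's theorem there is $\alpha\in K^\times$ with $|\alpha|_v\leq|\tau x|_v$ for all $v$. Then $\|\tau x/\alpha\|=|\tau x/\alpha|=D_K^{1/2}=\|\tau\|$, so $\|x/\alpha\|\leq D_K$.

(3) Give $K_\infty$ the Euclidean norm $(\sum_\sigma|y_\sigma|^2)^{1/2}$, where $\sigma$ runs over the $d$ complex embeddings. The dual lattice of $O_K$ is isometric to the inverse different. By the inequality of arithmetic and geometric means, its nonzero vectors have length at least $\sqrt d\,D_K^{-1/d}$. Banaszczyk \cite{Ban} proved that the covering radius of a lattice of rank $d$, multiplied by the first minimum of its dual, is at most $d/2$. So the covering radius $\varrho$ of $O_K$ satisfies $2\varrho\leq\sqrt d\,D_K^{1/d}$; compare \cite{Bay}. If $y$ has length at most $2\varrho$, then
\[ \prod_\sigma(1+|y_\sigma|^2)^{1/2}\leq(1+D_K^{2/d})^{d/2}\leq2^dD_K. \]
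Both assertions follow, since $\A=K+\A_{S_\infty}$ and a lattice is generated by its vectors of length at most $2\varrho$.
\end{proof}

\subsection{Siegel Sets}

\begin{prop}\label{reduction}
There is a constant $C_0$, depending only on $n$, with the following property. Let $\fS$ be the set of products $ya\kappa$, where $y\in\GL_n(\A)$ is upper triangular with $\|y\|<(2D_K)^{C_0}$, $a=\mathrm{diag}(a_1,\dots,a_n)$ with $a_1\geq\dots\geq a_n>0$, and $\kappa\in\cK$. Then $\fS$ is open and $\GL_n(\A)=\GL_n(K)\fS$.
\end{prop}

\begin{proof}
The products $ya$ form an open subset of the group of upper triangular adelic matrices, and the multiplication map of the Iwasawa decomposition is open. So $\fS$ is open.

Let $g\in\GL_n(\A)$. For $\delta\in\GL_n(K)$ write $\delta g=ut\kappa$, with $u$ upper unipotent, $t=\mathrm{diag}(t_1,\dots,t_n)$ and $\kappa\in\cK$. The number $|t_1\cdots t_i|^{-1}$ is the height of the subspace $\delta^{-1}(Ke_1+\dots+Ke_i)$ for the norms $|g_v^{-1}\cdot|_v$. By Northcott's theorem we may choose $\delta$ to minimize the product of these heights.

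For $x\in\GL_2(\A)$, Minkowski's theorem gives $0\neq\xi\in K^2$ with
\[ \prod_v|x^{-1}\xi|_v\leq(2^dD_K)^{1/2}|\det x|^{-1/2}. \]
Apply this to the diagonal block of $ut$ in rows $i$ and $i+1$. Changing only the $i$-th subspace of the flag, we see from minimality that $|t_i|^{-1}\leq(2^dD_K)^{1/2}|t_it_{i+1}|^{-1/2}$. That is, $|t_{i+1}|\leq2^dD_K|t_i|$. Hence the numbers $a_i=\bigl(|t_i|(2^dD_K)^{-i}\bigr)^{1/d}$ are nonincreasing.

By Lemma \ref{numbers}(2), after multiplying $\delta$ on the left by a diagonal matrix, we have $t=t'a$ with $\|t'\|\leq(2D_K)^C$. Next apply Lemma \ref{numbers}(3) to one superdiagonal at a time. After multiplying $\delta$ on the left by an upper unipotent matrix, all entries of $u$ are short. Then $y=ut'$ has $\|y\|\leq(2D_K)^C$.
\end{proof}

\begin{prop}\label{siegel}
Let $x,x'\in\fS$ and $\delta\in\GL_n(K)$. Let $\omega\in\GL_n(\A)$ be unitary at the infinite places. If $\delta x'=x\omega$, then $\|\delta\|\leq(2D_K\|\omega\|)^C$.
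\end{prop}

\begin{proof}
Write $x=ya\kappa$ and $x'=y'a'\kappa'$. Put $u=\kappa\omega\kappa'^{-1}$, which is unitary at the infinite places and has $\|u\|=\|\omega\|$. Put
\[ z=y^{-1}\delta y'=aua'^{-1}. \]
Since $y$ and $y'$ are upper triangular, $\delta_{ij}$ is a linear combination of the entries $z_{i'j'}$ with $i'\geq i$ and $j'\leq j$. At an infinite place, these entries have modulus at most $a_{i'}/a'_{j'}\leq a_i/a'_j$. Define $Q$ by $Q^d=n^{2d}\|y\|\|y'\|\|\omega\|$. Then
\[ \prod_v|\delta_{ij}|_v\leq(Qa_i/a'_j)^d. \]
So $\delta_{ij}=0$ whenever $a_i/a'_j<1/Q$. This set of pairs $(i,j)$ is stable under increasing $i$ and decreasing $j$. Hence $z_{ij}=0$, and therefore $u_{ij}=0$, for the same pairs.

The same argument applied to $\delta^{-1}$ shows that $(u^{-1})_{ji}=0$ whenever $a'_j/a_i<1/Q$. At an infinite place $u^{-1}=u^*$. So at such a place $u_{ij}\neq0$ forces $Q^{-1}\leq a_i/a'_j\leq Q$, and the entries of $z$ and $z^{-1}$ have modulus at most $Q$. Thus $\|z\|\leq(nQ)^d\|\omega\|$, and the bound for $\delta=yzy'^{-1}$ follows.
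\end{proof}

\end{document}
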